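\documentclass[a4paper]{article}
\usepackage{a4wide,amsmath,amsfonts,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newenvironment{pf}[1][Proof]{\noindent{\bf #1: }}{\qed\medskip\par}
\def\eps{\varepsilon}
\def\R{{\mathbb R}}
\def\HH{{\mathbb H}}
\def\PP{{\mathcal P}}
\def\EE{{\mathcal E}}
\def\qk{{\mathbf k}}
\DeclareMathOperator{\Det}{Det}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Families of surfaces lying in no set of small dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
The subject of this note is a converse to a packing theorem of Wisewell \cite{w:null}, which itself extends one of Sawyer \cite{sawyer}. Let $1\leq d<n$ and $m=n-d$. A map $f:\R^p\times\R^q\times\R^d\to\R^m$ defines surfaces
$$\Gamma(y,\omega)=\{(f(y,\omega,t),t):t\in\R^d\}\subseteq\R^n .$$
The parameters $y$ are prescribed, while $\omega$ may be chosen. For smooth $f$ her result reads as follows.
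\begin{thm}[Wisewell]\label{wis}
Suppose that $p\leq m\leq q$ and that $\partial f/\partial\omega$ is Lipschitz and has rank $m$. Then there is a function $\psi$ for which $\bigcup_y\Gamma(y,\psi(y))$ is a null set.
\end{thm}
Wisewell suggests that this count of parameters may be sharp. The borderline case $d=1$, $p=q=n-1$ is the curved Kakeya problem, and there one wants to know whether the null set must at least have dimension $n$. Some hypothesis is needed. In Bourgain's example \cite{bourgain}, where $f=(\omega_1-ty_2-t^2y_1,\ \omega_2-ty_1)$, the choice $\omega=(0,-y_2)$ puts every curve in the surface $x_1=tx_2$.

We shall show that if compression of this kind is impossible infinitesimally, then there is no loss of dimension at all. Write $a=(y,\omega)$, and let $f$ be smooth on a product $\mathcal A\times\mathcal T$ of open sets in $\R^N\times\R^d$, with $N>m$. We say that $f$ has {\em finite type} if, for every $a$ and every $m$-dimensional subspace $V\subseteq\R^N$, the function
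$$t\mapsto\det\Bigl(\frac{\partial f}{\partial a}(a,t)\Big|_V\Bigr)$$
has no zero of infinite order. Throughout, $\dim$ is Hausdorff dimension.

\begin{thm}\label{main}
Let $A\subseteq\mathcal A$ and $E\subseteq\R^n$ be non-empty, and suppose that for every $a\in A$ the set $\{t:(f(a,t),t)\in E\}$ has positive outer measure.
\begin{enumerate}
\item[(i)] If $f$ has finite type, then $\dim E\geq d+\min(m,\dim A)$.
\item[(ii)] If $f$ has finite type and $A$ is Borel, then $\dim f(A,t)=\min(m,\dim A)$ for almost every $t$.
\item[(iii)] If $N>2m$, the $\R^{2m}$-valued map $(f,\partial f/\partial t_1)$ has finite type, and $\dim A\geq2m$, then $E$ is not null.
\end{enumerate}
\end{thm}

These hypotheses hold generically. Recall that a H\"ormander phase $\phi(x,t;y)$, in coordinates where $\partial_x\nabla_y\phi$ is invertible, defines a family of curves by the equation $\nabla_y\phi=\omega$.

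\begin{thm}\label{generic}
Let $p\geq1$ and $q\geq m$, and let all variables range over compact boxes. The condition of finite type is open and dense in the $C^\infty$ topology among all families $f$, among the translation families $g(y,t)-\omega$, and among H\"ormander phases. If $p\geq2m$, the same is true of the condition in {\rm(iii)} in the first two classes.
\end{thm}

So for a generic family, and any function $\psi$ whatever,
$$\dim\bigcup_y\Gamma(y,\psi(y))\geq\min(n,d+p).$$
In particular, {\em for an open dense set of families of curves in $\R^n$, and for an open dense set of H\"ormander phases, every curved Kakeya set has dimension $n$}. Also, no null set will serve once $p\geq2m$.

The bound valid for every H\"ormander phase is $\lceil(n+1)/2\rceil$, due to Wisewell \cite{w:curves} and Bourgain and Guth \cite{bg}. For an open dense set of phases and odd $n$, Guo, Liu and Xi \cite{glx} obtained a strict improvement, equal to $2+\frac17$ when $n=3$. The problem for straight lines has been solved by Wang and Zahl \cite{wz} in $\R^3$ and in \cite{oai} in all dimensions. From the result for lines, full dimension follows for a dense set of families by work of Nadjimzadah \cite{nad}, and for the nowhere dense class satisfying Bourgain's condition by work of He and Jian \cite{hj}. The statement for an open dense set is proposed in \cite{nad}; see also \cite[Section~1.9]{ggnsz}.

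Most of the proof concerns polynomial curves. We first encode $E$ by a plurisubharmonic function $u$ of quaternionic variables. Next we attach to each curve the ellipsoid which best balances the depth of $u$ against the number of neighbouring curves it captures. The first variation of this problem is exactly what is needed to build a second function, whose Monge--Amp\`ere mass counts the ellipsoids. The passage to smooth surfaces is by Taylor approximation. No earlier Kakeya estimate is used.

\section[Definition of $u$]{Definition of $\boldsymbol u$}\label{s:u}
Let $\PP$ be the space of polynomial maps $\R\to\R^m$ of degree at most $\ell$ in a variable $\xi$, identified by their coefficients with $\R^M$, $M=(\ell+1)m$. Let $\PP'$ consist of those of degree less than $\ell$. For any polynomial, $\|\cdot\|$ is the supremum over $[0,1]$. We write $E_\delta$ for the $\delta$-neighbourhood of $E$. Sections \ref{s:u}--\ref{s:count} prove the following estimate.

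\begin{lem}\label{poly}
Let $N>m$ and $0<\delta\leq\tau\leq\frac12$. Let $F$ be a $C^2$ map from $B(0,2)\subseteq\R^N$ to $\PP$ such that $F$, $F'$ and $F''$ have norm at most $1$, and
$$\|\det(F'(a)e_1,\dots,F'(a)e_m)\|\geq\tau$$
for all $a$ and all orthonormal $e_1,\dots,e_m$. Let $\mu$ be a measure on $B(0,1)$ with $\mu(B(a,\rho))\leq\rho^\alpha$ for all balls, where $0\leq\alpha\leq m$. Given $\eps>0$ there is $\gamma>0$ such that, for each Borel set $E\subseteq\R^m\times[0,1]$, the set $A$ of those $a\in B(0,1)$ with $|\{s:(F(a)(s),s)\in E\}|\geq\delta^{\gamma^2}$ satisfies
$$\mu(A)\lesssim\tau^{-C_0}\delta^{\alpha-m-\eps}|E_\delta|.$$
Here $\gamma$ and the implied constant depend only on $m,N,\ell,\eps$, and $C_0$ depends only on $m$ and $N$.
\end{lem}

It is essential that $C_0$ does not depend on $\ell$. Accordingly, every exponent of $\tau$ below will depend only on $m$ and $N$. The constant in $\delta^{O(\gamma)}$ may also depend on $\ell$, and multiplicative constants may depend on $\ell$ and $\gamma$. We take $\gamma$ small, then $\delta$ small, and put
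$$L=\log(1/\delta),\qquad\eta=\delta^{(2N+2)\gamma}.$$

Regard $\HH^M$ as $\R^{4M}$. Periodic functions have period $1$ in each real coordinate and are integrated over a unit cube. We need four facts; for the theory behind the first three see Alesker \cite{alesker}.
\begin{enumerate}
\item Call a real symmetric matrix {\em Hermitian} if it commutes with right multiplication by quaternions. Averaging the conjugates of a symmetric matrix $S$ under right multiplication by $1,\mathbf i,\mathbf j,\qk$ gives a Hermitian matrix $\overline S$. For example, $\overline{z\otimes z}$ is $\frac14|z|^2$ times the orthogonal projection onto $z\HH$. The eigenvalues of a Hermitian matrix come in fours. We write $\sigma_j$ for the elementary symmetric functions of the $M$ numbers obtained by taking one from each four, and $\Det=\sigma_M$. By Newton's identities these are polynomials in the entries. On non-negative matrices $\Det=\det^{1/4}$.
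\item Put $Hw=\overline{\nabla^2w}$. A continuous $w$ satisfies $Hw\geq0$ as a distribution exactly when it is subharmonic on each line $z+e\HH$. Such functions are called plurisubharmonic. A supremum of them, if continuous, is again one.
\item\label{stokes} If $w$ is periodic and $C^{1,1}$, then $\int\Det(cI+Hw)=c^M$. By approximation it is enough to see that $\int\sigma_j(Hw)=0$ for $j\geq1$ when $w$ is a trigonometric polynomial. Polarise $\sigma_j$. Only frequencies with $z_1+\dots+z_j=0$ contribute. These lie in a quaternionic subspace of dimension less than $j$, so $\sigma_j$ vanishes on the span of the matrices $\overline{z_i\otimes z_i}$.
\item\label{green} Let $g\geq0$ be continuous on $\R^3$ or $\R^4$, with $\Delta g\leq\theta$ for a constant $\theta\geq0$. Suppose that $g\geq1$ on the support of a probability measure in $B(0,R)$ whose Newtonian potential is at most $\Lambda$. Then $g\geq c_R/\Lambda-C_R\theta$ on $B(0,R)$. To see this, compare $g+\theta(4R^2-|x|^2)$ with the Green pot%
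ential of the measure in $B(0,2R)$.
\end{enumerate}

Identify $\HH^M$ with $\PP\otimes\HH$. For a quaternion $t_*$ in the cube $[0,1]+[1,2]\mathbf i+[0,1]\mathbf j$, define the real subspace
$$Q=\{(\xi-t_*)b+Z\qk:\ b\in\PP',\ Z\in\PP\}.$$
It has dimension $2M-m$, and $\operatorname{dist}(Z,Q)\approx\|Z\|$ for $Z\in\PP$.

\begin{lem}\label{pot}
There is a choice of $t_*$, and there are periodic functions $u\in C^{1,1}$ and $\beta$ on $\HH^M$, such that
\begin{enumerate}
\item[(a)] $0\leq-u\leq\beta\leq1$, \ $Hu\geq-\eta\beta I$, \ $|\nabla u|\lesssim1/\delta$ \ and \ $\int\beta\lesssim\delta^{-O(\gamma)}|E_\delta|$;
\item[(b)] $|u(z+\zeta)|\leq e^{C|\zeta|}|u(z)|$ for $\zeta\in Q$;
\item[(c)] $-u(F(a)+z)\geq\delta^{2\gamma^2}$ for $a\in A$ and $|z|\leq\delta$.
\end{enumerate}
\end{lem}
\begin{pf}
Let $S=\{(s,Z)\in[0,1]\times\PP:\|Z\|\leq C,\ (Z(s),s)\in E\}$ with $C$ large. Then $|S_\delta|\lesssim|E_\delta|$ in $\R^{M+1}$. By mollifying an indicator function we obtain a smooth periodic $\psi:\HH^{M+1}\to[-1,0]$, independent of all the $\qk$-components, which equals $-1$ within $2\delta$ of $S$ and satisfies
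$$|\nabla^j\psi|\lesssim\delta^{-j},\qquad|\{\psi<0\}|\lesssim\delta^{2(M+1)}|E_\delta|.$$
Let $U$ be the supremum of the continuous periodic $w\leq\psi$ with $Hw\geq-\eta I$. The constant $-1$ is a competitor. Translating competitors shows that $U$ is $O(1/\delta)$-Lipschitz and independent of the $\qk$-components. So $U$ is itself a competitor, and hence so is $\frac12U(\cdot+z)+\frac12U(\cdot-z)-C|z|^2/\delta^2$. Thus $\nabla^2U$ is bounded above. Its trace is bounded below, so $U\in C^{1,1}$.

We claim that $\Det(\eta I+HU)=0$ at each point $z_0$ where $U<\psi$ and $U$ is twice differentiable. Otherwise, add $\theta(r^2/2-|z-z_0|^2)$ to the quadratic Taylor polynomial of $U$, with $\theta$ and then $r$ small. Taking the maximum of this and $U$ in $B(z_0,r)$, periodically, gives a larger competitor, which is absurd. Almost everywhere on $\{U=\psi\}$ we have $HU=H\psi$, and almost everywhere on $\{U=0\}$ we have $HU=0$. So Fact~\ref{stokes} gives
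$$\eta^{M+1}\leq\eta^{M+1}|\{U=0\}|+C\delta^{-2(M+1)}|\{\psi<0\}|,$$
that is, $|\{U<0\}|\lesssim\eta^{-M-1}|E_\delta|$. Choose $t_*$ so that the slice $\{z:U(t_*,z)<0\}$ obeys the same bound, and set
$$u(z)=c\int_{\PP'}U\bigl(t_*,z+(\xi-t_*)b\bigr)e^{-|b|}\,db,$$
where $c$ makes this an average. Define $\beta$ in the same way from the indicator of $\{U<0\}$. Then (a) and (b) hold.

For (c), let $|b|\leq1$ and put $g(t)=-U(t,F(a)+z+(\xi-t)b)$. We are restricting $-U$ to a quaternionic line with real direction. So $g$ is independent of the $\qk$-component of $t$, and as a function on $\R^3$ it satisfies $\Delta g\lesssim\eta$. For real $s$, the polynomial $F(a)+(\xi-s)b$ takes the value $F(a)(s)$ at $s$. Hence $g=1$ within $c\delta$ of a subset of $[0,1]$ of length $\delta^{\gamma^2}$. The uniform probability measure on the product of this subset with a disc of radius $c\delta$ has potential $\lesssim L\delta^{-\gamma^2}$. Fact~\ref{green} now gives $g(t_*)\gtrsim\delta^{\gamma^2}/L$.
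\end{pf}

\section{Each curve has a best ellipsoid}
For a positive definite Hermitian matrix $D$, let $\EE_D$ be the image of the unit ball under $D^{1/2}$. Let $w_D$ denote the convolution of a function $w$ with the Gaussian of covariance $D$. Volumes are taken in the appropriate dimension, and we put
$$\mathcal C(D)=\frac{|\EE_D|^{1/2}}{|\EE_D\cap Q|}.$$
This will play the part of the cross-section of a tube.

There are too many ellipsoids to pigeonhole, since they depend on about $M^2$ parameters. The next two lemmas will let us use only those of a special form. Let $Y=(Y_1,\dots,Y_m)\in\PP^m$ with $\det Y\not\equiv0$. Let $\Delta_Y$ be the set of $Z\in\PP$ such that replacing any one $Y_i$ by $Z$ does not increase $\|\det Y\|$. This is symmetric and convex, and contains each $Y_i$. Since $|\det Y|\geq\frac12\|\det Y\|$ on an interval of length $\gtrsim1$, Cramer's rule gives the second of the inclusions
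\begin{equation}\label{radii}
B\Bigl(0,\frac{c\|\det Y\|}{\max\|Y_i\|^{m-1}}\Bigr)\subseteq\Delta_Y\subseteq B(0,C\max\|Y_i\|);
\end{equation}
the first is immediate. Choose an ellipsoid in $\R^M$ between $\Delta_Y$ and $C\Delta_Y$. Its real matrix acts on $\HH^M$ as a Hermitian matrix $D_Y$, and $\EE_{D_Y}$ is comparable to the product of four copies of $\Delta_Y$.

\begin{lem}\label{vol}
\begin{enumerate}
\item[(a)] If each $Y_i$ lies in $\EE_D+Q$, then $\mathcal C(D)\gtrsim\|\det Y\|$.
\item[(b)] $\mathcal C(D_Y)\approx\|\det Y\|$.
\item[(c)] Let $W=(\EE_{D_Y}\cap Q)+\sum_i[-1,1]Y_i$. Then $W+W\iota\supseteq c\,\EE_{D_Y}$ for some unit imaginary quaternion $\iota$.
\end{enumerate}
\end{lem}
\begin{pf}
Let $|\det Y|$ attain its maximum on $[0,1]$ at $s$. As $t_*-s$ is orthogonal to $\qk$, there is a unit imaginary $\iota$ with $\qk\iota$ parallel to $t_*-s$. Let $\Psi(\zeta,c)=\zeta+\sum c_iY_i$ on $Q\times\R^m$, and consider $(x,x')\mapsto\Psi x+(\Psi x')\iota$, a map between spaces of dimension $4M$. The two copies of $\PP\qk$ go isometrically onto $\PP\qk+\PP\qk\iota$. Modulo this $\iota$-invariant subspace we may replace $t_*$ by $s$, and what remains is two copies of the map
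$$\PP'\times\R^m\to\PP,\qquad(b,c)\mapsto(\xi-s)b+\sum c_iY_i .$$
So the determinant has size $\approx|\det Y(s)|^2$. It is unchanged when elements of $Q$ are added to the $Y_i$. In (a) we may therefore move the $Y_i$ into $\EE_D$. Since $\EE_D\iota=\EE_D$, we get $|\EE_D\cap Q|^2\|\det Y\|^2\lesssim|\EE_D|$, as required.

By Cramer's rule, evaluation at $s$ maps $\Delta_Y$ into a set of volume $2^m\|\det Y\|$. Hence the set of $b$ with $(\xi-s)b\in\Delta_Y$ has volume $\gtrsim|\Delta_Y|/\|\det Y\|$. Multiplication by $\xi-s$ changes the norm of a polynomial of bounded degree by a bounded factor. So each such $b$ lies in $C\Delta_Y$, and $(\xi-t_*)b\in C\EE_{D_Y}$. Thus $|\EE_{D_Y}\cap Q|\gtrsim|\Delta_Y|^2/\|\det Y\|$, which with (a) proves (b). Finally, $W+W\iota$ is a symmetric convex subset of $C\EE_{D_Y}$, and we have just shown that its volume is $\approx|\EE_{D_Y}|$. This gives (c).
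\end{pf}

\begin{lem}\label{spread}
Let $W\subseteq B(0,R)$ be a symmetric convex subset of a $2M$-dimensional real subspace $X\subseteq\HH^M$, with $W+W\iota\supseteq B(0,1/R)$ for a unit imaginary $\iota$. Let $g\geq0$ be continuous, with $Hg\leq\theta I$ for some $\theta\geq0$, and with $g\geq1$ within distance $r\leq\frac12$ of $W$. Then $g\geq c(\log1/r)^{-M}-C\theta$ on the unit ball, where $c$ and $C$ depend only on $M$ and $R$.
\end{lem}
\begin{pf}
We have $\HH^M=X\oplus X\iota$, and so $W\supseteq X\cap B(0,1/R)$. Take a unit imaginary $\iota'$ orthogonal to $\iota$, and write $x\iota'=S_1x+(S_2x)\iota$ for $x\in X$. The equation $x\iota'\iota'=-x$ shows that $S_1$ and $S_2$ commute. They therefore have a common complex eigenvector. Any three complex numbers are dependent over $\R$, so some non-trivial real combination $c_0I+c_1S_1+c_2S_2$ kills a vector $x\neq0$. This says that $x(c_0\iota+c_1\iota'\iota+c_2\iota')\in X$. So the line $x\HH$ meets $X$ in a plane, and meets $W$ in a set containing a disc of radius $1/R$.

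The $r/2$-neighbourhood of a disc in $\R^4$ carries a probability measure with potential $\lesssim\log(1/r)$. So Fact~\ref{green} gives $g(z+e)\geq c/\log(1/r)-C\theta$ whenever $z$ is within $r/2$ of $\frac12W$ and $e\in x\HH$ has $|e|\leq R+2$. The projection of $\frac12W$ onto $(x\HH)^\perp$ satisfies the hypotheses with $M-1$ and $2R$. Induction, applied to $g(e+\cdot)$ on $(x\HH)^\perp$ for each $e\in x\HH$ with $|e|\leq1$, finishes the proof.
\end{pf}

Let $T=F'(a)\R^N+Q$. The sum is direct, since Hadamard's inequality gives $\|F'(a)v\|\geq\tau|v|$. Given $D$, let $P$ be the orthogonal projection onto $(D^{-1/2}T)^\perp$, and put $\widehat H=D^{1/2}(Hu_D)D^{1/2}$. Also put $\Lambda=2/(\gamma\eta)$.

\begin{lem}\label{best}
For each $a\in A$ there are a number $\rho$, orthogonal vectors $v_1,\dots,v_m\in\R^N$ and a Hermitian matrix $D$ with $\tr D\leq1$ such that, writing $Y_i=F'(a)v_i$,
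\begin{enumerate}
\item[(a)] $\tau^{C}\delta^{1+2\gamma}\lesssim\rho\lesssim1/\tau$ \ and \ $\tau\rho\leq|v_i|\leq\rho/\tau^2$;
\item[(b)] $\delta^\gamma D_Y\leq D\leq\delta^{-\gamma}D_Y$;
\item[(c)] at the point $F(a)$ we have $-u_D\geq\eta$ and \ $2\overline P+\Lambda(\widehat H+2D)\geq(1-\gamma)I$.
\end{enumerate}
\end{lem}
\begin{pf}
Give $T$ the product measure of $\R^N\times Q$, and define
$$h(D)=-u_D(F(a))-\tr D,\qquad G(D)=\frac{|\EE_D\cap T|}{|\EE_D|^{1/2}},\qquad\Phi=\log h+\gamma\log G,$$
with $\Phi=-\infty$ where $h\leq0$. We shall find a near maximum of $\Phi$ of the special form, and then perturb it.

Suppose that $h(D)>0$, so that $\tr D<1$. Let the ellipsoid $B_D=\{v\in\R^N:F'(a)v\in\EE_D+Q\}$ have semi-axes $\rho_ie_i$, where $1/\tau\gtrsim\rho_1\geq\dots\geq\rho_N$, and put $\rho=\rho_m$. We have $G(D)\approx|B_D|/\mathcal C(D)$. For a set $J$ of $m$ indices, the number $d_J=\|\det(F'(a)e_i)_{i\in J}\|$ lies in $[\tau,1]$. Choose $J$ to maximise $d_J\prod_{i\in J}\rho_i$. Comparison with $\{1,\dots,m\}$ shows that $\rho_i\geq\tau\rho$ for $i\in J$ and $\rho_i\leq\rho/\tau$ for $i\notin J$. By Lemma~\ref{vol}(a),
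\begin{equation}\label{gain}
G(D)\lesssim d_J^{-1}\prod_{i\notin J}\rho_i\lesssim\min(\delta^{-N},\ \tau^{-C}\rho^{N-m}).
\end{equation}
So $\Phi$ is bounded above. Fix $D_0$ with $\Phi(D_0)\geq\sup\Phi-1$, and let $\rho_i$, $e_i$ and $J$ refer to $D_0$ from now on. Now $h(\delta^2I)\gtrsim\delta^{2\gamma^2}$ by Lemma~\ref{pot}(c), and $G(\delta^2I)\gtrsim\delta^{N-m}$. As $h\leq1$ and $G(D_0)\lesssim\delta^{-N}$, it follows that
$$h(D_0)\gtrsim\delta^{(2N+1)\gamma}=\delta^{-\gamma}\eta,\qquad G(D_0)\gtrsim\delta^{N-m+2\gamma}.$$
Put $v_i=\min(\rho_i,\rho/\tau^2)e_i$ for $i\in J$. Then (a) holds by \eqref{gain}.

We compare $D_Y$ with $D_0$. Let $J'$ arise from $J$ by exchanging $i\in J$ for $l\notin J$. Then $d_{J'}\rho_l\leq d_J|v_i|$. Indeed this is the maximality of $J$ if $|v_i|=\rho_i$, and otherwise $\rho_l\leq\tau|v_i|$. So $\rho_lF'(a)e_l\in\Delta_Y$. Thus $B_{D_Y}$ contains all the $v_i$ and all these $\rho_le_l$, and Lemma~\ref{vol}(b) and \eqref{gain} give
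$$G(D_Y)\gtrsim G(D_0).$$

Next let $h_0=-u_{D_0}(F(a))\gtrsim\delta^{-\gamma}\eta$. The derivative of $u_D$ in a Hermitian direction $S$ is $\frac12\tr(S\,Hu_D)$, so $u_D+\eta\tr D$ increases with $D$. For $z\in m\EE_{D_0}$, the Gaussian of covariance $D_0$ centred at $z$ dominates a fixed multiple of that of covariance $D_0/2$ centred at $0$. Therefore
$$-u(F(a)+z)\geq-u_{D_0}(F(a)+z)-\eta\geq-c\,u_{D_0/2}(F(a))-\eta\gtrsim h_0 .$$
Each $Y_i$ lies in $\EE_{D_0}+Q$, so $\|Y_i\|^2\lesssim\tr D_0\leq h_0$, and $\tr D_Y\lesssim h_0\leq1$ by \eqref{radii}. Lemma~\ref{pot}(b) now gives $-u\gtrsim h_0$ on $F(a)+W$, with $W$ as in Lemma~\ref{vol}(c). The Lipschitz bound extends this to a $\delta^2$-neighbourhood. Apply Lemma~\ref{spread} in coordinates in which $\EE_{D_Y}$ is the unit ball, with $\theta\lesssim\delta^\gamma$. We get $-u\gtrsim L^{-M}h_0$ on $F(a)+\EE_{D_Y}$. Hence $D_1=L^{-M-1}D_Y$ satisfies $h(D_1)\gtrsim L^{-M}h_0$ and
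$$\Phi(D_1)\geq\sup\Phi-C\log L .$$

Define the distance between $D$ and $D'$ as the least $\theta$ with $e^{-\theta}D'\leq D\leq e^\theta D'$. Closed balls in this metric are compact, so some $D$ maximises $\Phi(D)-\gamma^2\operatorname{dist}(D,D_1)$. Its distance from $D_1$ is $\lesssim\log L$. This gives (b), and since $\Phi(D)\geq\Phi(D_1)$ it also gives $h(D)\geq\eta$.

Finally, let $e$ be a unit vector and $S$ the projection onto $e\HH$. Move along $D^{1/2}(I+\theta S)D^{1/2}$, $\theta\geq0$. At $\theta=0$ the derivative of $h$ is $-2\langle(\widehat H+2D)e,e\rangle$, and that of $\log G$ is
$$\tfrac12\tr\bigl(S(I-P)\bigr)-\tfrac14\tr S=1-2\langle\overline Pe,e\rangle .$$
The derivative of $\Phi$ is at most $\gamma^2$. As $\widehat H+2D\geq0$ and $h\geq\eta$, this is (c).
\end{pf}

\section{There are few ellipsoids}\label{s:count}
If $2\overline P\geq I$, then the logarithm of the distance from $T$, measured using $D$, is plurisubharmonic. Lemma~\ref{best}(c) says that $u$ makes good any failure of this inequality. We now exploit this.
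\medskip

\begin{pf}[Proof of Lemma~\ref{poly}]
We first divide $A$ into classes. By Lemma~\ref{best}, $\|Y_i\|\leq\rho/\tau^2$ and $\|\det Y\|\geq\tau^{m+1}\rho^m$. By \eqref{radii}, changing the $Y_i$ by at most $c\tau^{3m}\rho$ changes $\Delta_Y$ by a bounded factor. So $D_Y$ is determined up to a bounded factor by the dyadic size of $\rho$, by $a$ to within $c\tau^C$, and by the $v_i$ to within $c\tau^C\rho$. Lemma~\ref{best}(b) then leaves $\delta^{-O(\gamma)}$ possibilities for $D$ to within distance $\eta^2$. The semi-axes of $\EE_D$ lie between $c\tau^C\delta^\gamma\rho$ and $C\tau^{-C}\delta^{-\gamma}\rho$.

Let $r=\tau^{C_1}\delta^{C_1\gamma}$, with $C_1=C_1(m,N)$ large. We can thus split $A$ into $\lesssim\tau^{-C}\delta^{-O(\gamma)}$ classes, in each of which $a$ varies by at most $r$, $\rho$ by a factor $2$, and $D$ by at most $\eta^2$. Fix a class $A_0$ and a member $a_0$, and let $\rho$, $D$, $T$, $P$ be those of $a_0$. We shall show that
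\begin{equation}\label{goal}
\mu(A_0)\lesssim\tau^{-C}\delta^{-O(\gamma)}\rho^{\alpha-m}|E_\delta|,
\end{equation}
in the sense of outer measure. In view of Lemma~\ref{best}(a), this proves the lemma when $\gamma$ is small enough.

For $a\in A_0$ define the tube
$$\Omega_a=F(a)+\bigl(Q\cap B(0,\eta^2)\bigr)+\eta^2\EE_D .$$
Use coordinates in which $\EE_D$ is the unit ball. Since $|u|\leq1$, both $u_D$ and its Hessian change by $O(\eta^2)$ when $D$ is changed by $\eta^2$. By Lemma~\ref{pot}(b), they also vary by $O(\eta^2)$ on $\Omega_a$. Our choice of $r$ makes $P$ vary by $o(1)$ over the class, as $\delta\to0$. So on every tube
\begin{equation}\label{good}
-u_D\geq\eta/2,\qquad2\overline P+\Lambda(\widehat H+2D)\geq(1-2\gamma)I .
\end{equation}
Let $\chi_0$ be a smooth function of the pair $(u_D,\widehat H)$, with values in $[0,1]$ and first two derivatives $\lesssim\delta^{-O(\gamma)}$. Choose it to be $1$ where \eqref{good} holds, and supported where \eqref{good} holds with $\eta/4$ and $3\gamma$ in place of $\eta/2$ and $2\gamma$. Let $\chi$ be $\chi_0(u_D,\widehat H)$ times a standard bump function, equal to $1$ on $B(F(a_0),\frac18)$ and supported in $B(F(a_0),\frac14)$. Then $\chi=1$ on the tubes.

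The derivatives of $\chi$ are large, but they are dominated by the Hessian of a bounded function. Put $v=(e^u)_{2D}$ and $\Theta=Hv+2\beta_{2D}I$. From $H(e^u)=e^u(Hu+\overline{\nabla u\otimes\nabla u})$ we see that
$$\Theta\geq e^{-1}\bigl[(Hu+\beta I)+\beta I+\overline{\nabla u\otimes\nabla u}\bigr]_{2D},$$
and the three terms in the bracket are non-negative. Let $g$ be $u_D$ or an entry of $\widehat H$. Then $g$ is the convolution of $u$ with a kernel bounded in absolute value by a constant times the Gaussian of covariance $2D$. Hence $\pm Hg\lesssim\Theta$, and by the Cauchy--Schwarz inequality $\overline{\nabla g\otimes\nabla g}\lesssim\Theta$. Let $\beta'$ be the indicator of $\{-u_D\geq\eta/4\}$. The chain rule gives
\begin{equation}\label{cut}
\pm H(\chi^2),\quad\overline{\nabla\chi\otimes\nabla\chi},\quad\chi^2\Lambda(Hu_D+2I)\ \lesssim\ \delta^{-O(\gamma)}(\Theta+\beta'I).
\end{equation}

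Next we construct a function adapted to the family. Take $F(a_0)$ as origin, and let $\pi$ be the orthogonal projection onto $Q^\perp$. By the inverse function theorem, $\pi F$ parametrises near $a_0$ a graph over $\pi T$, tangent to $\pi T$ at $0$ and with second derivatives $\lesssim\tau^{-C}$. Multiply the graphing function by a cut-off to $|\pi z|\lesssim r$. This gives a $C^2$ map $\Xi$ of $\HH^M$, supported where $|\pi z|\lesssim r$, such that
$$|\Xi|\lesssim r,\qquad|\nabla\Xi|\lesssim r\tau^{-C},\qquad|\nabla^2\Xi|\lesssim\tau^{-C},$$
and $z-\Xi(z)\in T$ whenever $z\in F(a)+Q$ with $a\in A_0$. Define
$$R(z)=1+\bigl|PD^{-1/2}(z-\Xi(z))\bigr|^2,\qquad\varphi=R^\kappa,\qquad\kappa=5\gamma .$$
Then $R\lesssim1$ on the tubes and $\varphi\lesssim\delta^{-O(\gamma)}$ on the support of $\chi$. Note that $PD^{-1/2}$ kills $Q$, and that the eccentricity of $\EE_D$ is $\lesssim\tau^{-C}\delta^{-2\gamma}$. So for $C_1$ large the terms involving $\Xi$ are negligible, and
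$$D^{1/2}(\nabla^2R)D^{1/2}=2P+o(1),\qquad|D^{1/2}\nabla R|^2\leq(4+o(1))R .$$
Since $\overline{z\otimes z}\leq\frac14|z|^2I$, we obtain
$$D^{1/2}(H\varphi)D^{1/2}\geq\kappa R^{\kappa-1}\bigl(2\overline P-(1-\kappa+o(1))I\bigr).$$
On the support of $\chi$ it follows that
$$H\varphi\geq\kappa R^{\kappa-1}\bigl(\gamma D^{-1}-\Lambda(Hu_D+2I)\bigr),\qquad\overline{\nabla\varphi\otimes\nabla\varphi}\lesssim\varphi R^{\kappa-1}D^{-1}.$$
Now expand $H(\chi^2\varphi)$. Bound the cross term by a small multiple of $\chi^2\varphi^{-1}\overline{\nabla\varphi\otimes\nabla\varphi}$ plus a large multiple of $\varphi\,\overline{\nabla\chi\otimes\nabla\chi}$, and use \eqref{cut}. The result is
$$H(\chi^2\varphi)\geq c\chi^2R^{\kappa-1}D^{-1}-\Lambda'(\Theta+\beta'I)$$
for a constant $\Lambda'\lesssim\delta^{-O(\gamma)}$, which involves no power of $\tau$.

Extend $\chi^2\varphi$ periodically, and put $w=\chi^2\varphi+\Lambda'v$ and $\beta''=(2\beta_{2D}+\beta')/3$. Then $0\leq\beta''\leq1$, and $\int\beta''\lesssim\delta^{-O(\gamma)}|E_\delta|$ by Lemma~\ref{pot}(a). Moreover
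$$3\Lambda'I+Hw\geq3\Lambda'(1-\beta'')I+c\chi^2R^{\kappa-1}D^{-1}.$$
Take $\Det$ of each side and integrate. By Fact~\ref{stokes},
$$(3\Lambda')^M\geq(3\Lambda')^M\Bigl(1-M\int\beta''\Bigr)+\frac{c\,\bigl|\bigcup_{a\in A_0}\Omega_a\bigr|}{\Det D},$$
and so $\bigl|\bigcup\Omega_a\bigr|\lesssim\delta^{-O(\gamma)}|E_\delta|\Det D$.

On the other hand $\Det D\approx|\EE_D|^{1/2}$ and $|\Omega_a|\gtrsim\eta^{8M}|\EE_D|/|\EE_D\cap Q|$. So Lemmas \ref{vol}(b) and \ref{best} give
$$|\Omega_a|/\Det D\gtrsim\delta^{O(\gamma)}\mathcal C(D)\gtrsim\delta^{O(\gamma)}\tau^{m+1}\rho^m .$$
Within $A_0$ we have $\operatorname{dist}(F(a)-F(a'),Q)\gtrsim\tau|a-a'|$. So the tubes are disjoint when their parameters are $\rho'$-separated, where $\rho'=C\tau^{-C}\delta^{-\gamma}\rho$. Hence $A_0$ is covered by $\lesssim\tau^{-C}\delta^{-O(\gamma)}\rho^{-m}|E_\delta|$ balls of radius $\rho'$. This proves \eqref{goal}.
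\end{pf}

\section{Smooth families}
\begin{lem}\label{smooth}
Let $f$ have finite type. Each point of $\mathcal A\times\mathcal T$ has a neighbourhood $\mathcal A_0\times\mathcal T_0$ with the following property. Let $\mu$ be a measure on $\mathcal A_0$ with $\mu(B(a,\rho))\leq\rho^\alpha$ for all balls, $0\leq\alpha\leq m$. Let $\nu$ be the image of $d\mu\,dt$ on $\mathcal A_0\times\mathcal T_0$ under $(a,t)\mapsto(f(a,t),t)$. Then for each $\eps>0$ there is $\sigma>0$ such that, for all Borel $E$ and $0<\delta<1$,
$$\nu(E)\lesssim\delta^\sigma+\delta^{\alpha-m-\eps}|E_\delta| .$$
\end{lem}
\begin{pf}
The Grassmannian is compact. So there is $K$ such that, near the given point, each determinant in the definition of finite type has a $t$-derivative of order at most $K$ which is $\gtrsim1$ in absolute value.

Suppose that $d=1$. Take $\ell>K$, put $r=\delta^{1/\ell}$, and cut $\mathcal T_0$ into intervals $t_0+r[0,1]$. For each of them let $F(a)$ be the Taylor polynomial of degree $\ell$ of $s\mapsto f(a,t_0+rs)$. The error is at most $\delta$ when $\delta$ is small. After fixed dilations, $F$ satisfies the hypotheses of Lemma~\ref{poly} with $\tau=cr^K$, because truncation does not affect the $K$-jets of the determinants. Apply that lemma to the rescaled piece of $E_\delta$. The parameters outside its set $A$ contribute $\lesssim\delta^{\gamma^2}r$ to $\nu(E)$. Summing over the intervals,
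$$\nu(E)\lesssim\delta^{\gamma^2}+\delta^{-(KC_0+1)/\ell}\,\delta^{\alpha-m-\eps}|E_\delta| .$$
Since $C_0$ is independent of $\ell$, we finish by taking $\ell$ large.

For $d>1$, let $c(s)=(s,s^{K+1},\dots,s^{(K+1)^{d-1}})$. Composition with $c$ is injective on polynomials of degree at most $K$. Along the curve $t=t_0+\theta c(s)$, $0\leq s\leq1$, the Taylor polynomial of degree $K$ of each determinant therefore has, at every $s$, a $(K+1)^d$-jet of size $\gtrsim\theta^K$. The remainder contributes $O(\theta^{K+1})$. So for a small fixed $\theta$ the families $f(a,t_0+\theta c(s))$ satisfy the hypothesis with $d=1$, uniformly in $t_0$. Apply the case already proved and integrate in $t_0$.
\end{pf}

\begin{pf}[Proof of Theorem~\ref{main}]
For (i) and (iii) we may enlarge $E$ to a Borel set of the same dimension and outer measure. We may then enlarge $A$ to the Borel set of all $a$ satisfying the hypothesis. By Frostman's lemma and a countable covering, it suffices to study the measures $\nu$ of Lemma~\ref{smooth}.

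For dyadic $\delta$, let $E^\delta$ be the set of $z$ with $\nu(B(z,\delta))\geq\delta^{d+\alpha-2\eps}$. Its $\delta$-neighbourhood has volume $\lesssim\delta^{m-\alpha+2\eps}$, so $\sum_\delta\nu(E^\delta)<\infty$. By the Borel--Cantelli lemma, $\nu$ has lower local dimension at least $d+\alpha$ almost everywhere. This proves (i). As $f$ is Lipschitz in $t$,
$$\delta^d\mu\{a':|f(a',t)-f(a,t)|\leq\delta/2\}\lesssim\nu\bigl(B((f(a,t),t),\delta)\bigr).$$
So for almost every $t$ the image of $\mu$ under $f(\cdot,t)$ has lower local dimension at least $\alpha$ almost everywhere. This proves (ii), the upper bound being trivial.

For (iii), take $\alpha=2m-\frac1{100}$. Insert a smooth cut-off in $t$ into the definition of $\nu$, and let $\tilde\nu$ be the corresponding measure for $(f,\partial f/\partial t_1)$. We show that $\nu$ is absolutely continuous. Fix a smooth, even, compactly supported mollifier. For dyadic $\lambda$, let $\nu_\lambda$ be the difference between the mollifications of $\nu$ in $x\in\R^m$ at the scales $1/\lambda$ and $2/\lambda$. These mollifications are integrable functions, so it is enough to prove $\|\nu_\lambda\|_1\lesssim\lambda^{-c}$.

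Take $|h|\leq1$ supported in a fixed ball. Apply the same difference operator to $h$, and then mollify in $t$ at the scale $\lambda^{-2}$. Call the result $g$. It is $O(\lambda)$-Lipschitz in $x$, and $\int h\,\nu_\lambda=\int g\,d\nu+O(1/\lambda)$. Let $g^*(x,v,t)$ be a smooth average of $g(x+sv,t+se_1)$ over $|s|\leq\lambda^{-3/4}$. Taylor's theorem gives
$$\int g\,d\nu=\int g^*\,d\tilde\nu+O(\lambda^{-1/2}).$$
At a frequency $(\xi,\xi')\in\R^m\times\R^d$, the multiplier of this average decays rapidly in $\lambda^{-3/4}|\xi\cdot v+\xi'_1|$. Its square has integral $\lesssim\lambda^{3/4}/|\xi|$ over a bounded set of $v$. The squared multiplier of the difference operator is $\lesssim|\xi|/\lambda$. So, with $v$ bounded, Plancherel's theorem gives $\int|g^*|^2\lesssim\lambda^{-1/4}$. As $g^*$ is $O(\lambda^2)$-Lipschitz, the set $S=\{|g^*|\geq\lambda^{-1/16}\}$ satisfies $|S_\delta|\lesssim\delta^{1/24}$ for $\delta=\lambda^{-3}$. Lemma~\ref{smooth}, with $2m$ in place of $m$, gives $\tilde\nu(S)\lesssim\lambda^{-c}$, and the bound for $\nu_\lambda$ follows.
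\end{pf}

\begin{pf}[Proof of Theorem~\ref{generic}]
Openness follows from compactness. By Thom's jet transversality theorem, density follows if the jets at which the condition fails lie in semialgebraic sets of arbitrarily large codimension.

Suppose that finite type fails at some point, for the subspace $V$. Let $t$ denote the variable $t_1$ measured from that point, and let $S(t)$ be the Taylor series of $\partial f/\partial a$. For every $j$, the Smith normal form provides a $V$-valued polynomial $v(t)$ of degree less than $j$, with one coordinate identically $1$, such that $Sv\equiv0\bmod t^j$. There are $(m-1)j$ parameters in $v$ and boundedly many in $V$. For each choice there are $mj$ independent linear conditions on $S$. So the codimension is at least $j-O(1)$.

For translation families $S=(\partial g/\partial y,-I)$. The $y$-part of $v(0)$ is then non-zero, so there are still $mj$ conditions. For phases, $S$ is an invertible matrix times $(\nabla_y^2\phi,-I)$, evaluated along the curve. Adding to $\phi$ a quadratic form in $y-y_0$, with coefficients depending on $t$, leaves the curve with $y=y_0$ in place and changes $\nabla_y^2\phi$ by an arbitrary symmetric matrix. A symmetric matrix can take a given non-zero vector to any vector, so the count is the same.

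For $(f,\partial f/\partial t_1)$ we have $\dim V=2m$ and $Sv\equiv S'v\equiv0\bmod t^j$. Hence $Sv'\equiv0\bmod t^{j-1}$. Let $i$ be the order of vanishing of $v'$, or $j-1$ if $v$ is constant. Then $v$ has $(2m-1)(j-i)$ parameters. If $i<j-1$, the vectors $v$ and $v'/t^i$ are independent at $0$, and for translation families so are their $y$-parts, since both lie in the kernel of $S(0)$. There are therefore $mj+m(j-1-i)$ conditions, and the codimension is again at least $j-O(1)$.
\end{pf}

\section{Discussion}
Theorem~\ref{main} settles the generic count of parameters as far as dimension is concerned, but not completely for measure. A generic family satisfying Wisewell's rank hypothesis can be packed in a null set when $p\leq m$, and cannot when $p\geq2m$. For $m<p<2m$ we have proved only that the union has dimension $n$. We expect it to have positive measure.

Part (ii) is a nonlinear restricted projection theorem in every dimension and codimension. Results of this kind were known for $m=1$ (Pramanik, Yang and Zahl \cite{pyz}, Zahl \cite{zahl}), for orthogonal projections from $\R^3$ to planes \cite{six}, and for projections onto the osculating spaces of a non-degenerate curve \cite{ggw}. For families linear in $a$ and analytic in $t$ on a connected domain, finite type is also necessary: if it fails for $V$, take $A$ to be a piece of $V$. Straight lines do not have finite type when $n\geq3$, so our theorem complements those of \cite{wz,oai,hj} rather than containing them.

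Several ingredients are borrowed. The replacement of a polynomial curve by the lines $F(a)+(\xi-t)b$ is Nadjimzadah's lifting \cite{nad}. The envelope in Lemma~\ref{pot} follows Bedford and Taylor \cite{bt}, and it does the work of the vanishing polynomial in Dvir's argument \cite{dvir}. We know the manuscript \cite{oai} only at second hand. According to \cite{hj} it too uses an auxiliary differential equation, and we claim no priority for the idea of Section~\ref{s:u}. The choice of a Gaussian in Lemma~\ref{best} is modelled on the normalisation of Brascamp--Lieb data \cite{bcct}, and the perturbation at its end is Ekeland's \cite{ekeland}.

\end{document}
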